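\documentclass[12pt]{amsart}
\usepackage[letterpaper, margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[hidelinks]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}

\newcommand{\Mg}{\mathcal{M}_g}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fb}{\mathfrak{b}}
\newcommand{\D}{\mathsf{D}}
\newcommand{\HH}{\mathrm{H}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Kb}{\overline{K}}
\newcommand{\kb}{\overline{k}}
\newcommand{\ck}{\check{\Gamma}}
\DeclareMathOperator{\Out}{Out}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Lie}{Lie}
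\DeclareMathOperator{\pr}{pr}

\title{Dominant maps to $\mathcal{M}_g$ and the anabelian conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $g\geq5$, and let $B$ be a smooth variety over a $p$-adic field or a finitely generated extension of $\QQ$. We show that a Galois-compatible homomorphism from $\pi_1(B)$ to the arithmetic procongruence mapping class group comes from a dominant morphism $B\to\Mg$ if and only if it is open and some inertia group at infinity maps, up to finite index, onto the Dehn twists of a $3$-connected pants decomposition. This is a Hom-form of Grothendieck's anabelian conjecture for $\Mg$. The family of curves is constructed from the homomorphism, as a spectral curve of its $p$-adic Higgs field.
\end{abstract}

\maketitle

\section{Introduction}
In this paper $g\geq5$, and $k$ is a subfield of a finite extension of $\QQ_p$. This includes every finitely generated extension of $\QQ$.

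\subsection{Main result}
Ma \cite{Ma} uses the homology of the mapping class group $\Gamma_g$ to show that the components of the Picard scheme are the only torsors under the universal Jacobian. Grothendieck \cite{Gro} expected the fundamental group to control much more of the geometry of $\Mg$. He predicted that $\Mg$ is anabelian, so that families of curves can be recovered from homomorphisms of fundamental groups. We prove a form of this for families that dominate $\Mg$.

Let $S$ be a closed oriented surface of genus $g$, let $\pi=\pi_1(S)$, and let $\Pi$ be its profinite completion. Let $\ck_g$ be the closure of $\Gamma_g$ in $\Out(\Pi)$, and let $\ck_{g,k}$ be the image of $\pi_1(\mathcal{M}_{g,k})$ in $\Out(\Pi)\times G_k$. It is an extension of $G_k$ by $\ck_g$. For a pants decomposition $P$ of $S$, let $\cT_P\cong\widehat{\ZZ}^{3g-3}$ be the closed subgroup generated by its Dehn twists. We call $P$ \emph{$3$-connected} if its dual graph is simple and stays connected when any two vertices are deleted. Prism graphs give examples for all $g\geq5$.

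Let $B$ be a smooth geometrically connected $k$-variety. We say that $\varphi\colon\pi_1(B)\to\ck_{g,k}$ \emph{degenerates along $P$} if some dense open subset of $B_{\kb}$ has a smooth compactification with simple normal crossings boundary, and a boundary point $b$ whose inertia group $I_b\cong\widehat{\ZZ}(1)^r$ has image commensurable with a conjugate of $\cT_P$.

\begin{theorem}\label{main}
For a continuous homomorphism $\varphi\colon\pi_1(B)\to\ck_{g,k}$ over $G_k$, the following are equivalent.
\begin{enumerate}
\item[(a)] $\varphi$ is $\ck_g$-conjugate to $f_*$ for a dominant morphism $f\colon B\to\mathcal{M}_{g,k}$.
\item[(b)] $\varphi$ is open and degenerates along every pants decomposition.
\item[(c)] $\varphi$ is open and degenerates along one $3$-connected pants decomposition.
\end{enumerate}
The morphism $f$ is unique up to unique isomorphism.
\end{theorem}

The implication (c)$\Rightarrow$(a) is an existence theorem of Fontaine--Mazur type. No curve is given in advance, and no de Rham condition is assumed. In particular, the pullback of $\HH_1(S,\widehat{\ZZ})$ along $\varphi$ is the Tate module of a Jacobian over $B$, and the pullback of the extension class of $\mathrm{Pic}^1$ studied in \cite{Ma} is the class of an algebraic torsor.

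Neither condition in (c) can be omitted. A general complete intersection curve in $\Mg$ gives an open homomorphism without being dominant. The local fundamental group at a maximally degenerate curve gives a homomorphism from $\pi_1(\mathbb{G}_m^{3g-3})$ that comes from no morphism. We do not decide whether every open homomorphism is geometric. We also say nothing about the congruence kernel $\ker(\widehat{\Gamma}_g\to\ck_g)$, which is conjecturally trivial. Earlier results are discussed in Section \ref{relation}.

\subsection{Sketch of the proof}
First, known anabelian results reduce the theorem to constructing a curve over $K=\mathbb{C}_p(B)$ with monodromy $\varphi$.

Then the $p$-adic Simpson correspondence gives $3g-3$ commuting outer derivations of the Malcev Lie algebra of each finite cover of $S$. For a cohomology class $\alpha$ that plays the role of a holomorphic one-form, they give commuting operators with $2g-2$ joint eigenvalues, which play the role of the zeros of $\alpha$. As $\alpha$ moves in a pencil, the eigenvalues trace out a curve $X$.

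Next, cup products turn the eigenspaces into commutative algebras, and these define covers of $X$. This needs a rigidity statement, Proposition \ref{key}. We prove it in the last section, by deforming away from the boundary point and using the openness of $\varphi$ to change the pants decomposition.

Finally, the large monodromy forces $X$ to have genus $g$, and the covers to be connected and \'etale.

\section{Preparation}
\subsection{Some anabelian results}
\begin{proposition}\label{known}
\begin{enumerate}
\item \cite[Theorem A]{Mo1} Over a subfield of a finitely generated extension of $\QQ_p$, isomorphisms of hyperbolic curves correspond bijectively to Galois-equivariant outer isomorphisms of their geometric fundamental groups.
\item \cite[Theorems 1.2, 2.10]{Sti} In characteristic zero, a family of smooth proper genus-$g$ curves over a dense open subset of a smooth variety extends uniquely to the variety if its outer monodromy extends.
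\item \cite[Theorem D]{HM} An open subgroup of $\ck_g$ has trivial centralizer in $\Out(\Pi)$.
\item \cite[Theorem 4.9, Corollary 4.11]{BF} The centralizer in $\ck_g$ of an open subgroup of $\cT_P$ contains $\cT_P$ with finite index.
\item \cite[Theorem 1.6]{Mo2}, \cite[Theorem B]{HM} Suppose that on $\HH_1$ of every finite cover, $\iota\in\Out(\Pi)$ carries the subgroups generated by the pants and by the curves of $P'$ to those of $P$. Then $\iota$ comes from an isomorphism of the two graphs of groups. If $P'=P$ and this isomorphism is trivial on the graph and inner on the vertex groups, then $\iota\in\cT_P$.
\end{enumerate}
\end{proposition}

From now on we fix a $3$-connected $P$, with dual graph $\D$, pants $S_z$ and curves $c_e$. A \emph{piece} is one pair of pants or the union of two adjacent ones.

\begin{lemma}\label{translate}
Every finite index subgroup of $\Gamma_g$ contains an element $\gamma$ with the following property. For every piece $\Sigma$ of $P$, the group $\widehat{\pi}_1(\Sigma)$ injects into the profinite fundamental group of the dual graph of $\gamma P$.
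\end{lemma}
\begin{proof}
By Zariski density in $\mathrm{Sp}_{2g}$, choose $\gamma$ so that the Lagrangians spanned by $P$ and $\gamma P$ are transverse. The complement of $\Sigma$ is connected, so $\HH_1(\Sigma,\QQ)$ injects into the first Lagrangian, and hence into $\HH_1$ of the graph of $\gamma P$. A homomorphism of finitely generated free groups that is injective on $\HH_1$ is injective. By M.~Hall's theorem it stays injective after completion.
\end{proof}

\subsection{The $p$-adic Simpson correspondence}
Put $C=\mathbb{C}_p$. We normalize signs so that $\QQ_p(1)$ has weight $-1$.

\begin{proposition}[{\cite{LZ}, \cite[\S\S3.2--3.4]{DLLZ}, \cite{Shi}, \cite[\S\S2--3]{Pet}}]\label{simpson}
Let $B$ be a smooth connected variety over a finite extension $k$ of $\QQ_p$. There is an exact tensor functor, compatible with pullback, that sends a $\QQ_p$-local system $\mathbb{L}$ to an algebraic vector bundle $\cH(\mathbb{L})$ on $B_C$ with a Higgs field $\theta$ and a Sen endomorphism $\Theta$. We have $[\Theta,\theta(\xi)]=-\theta(\xi)$, and $\Theta$ has constant eigenvalues.

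Let $b$ be a rational point of a simple normal crossings boundary $t_1\cdots t_r=0$, and suppose that $I_b$ acts unipotently. Then $\cH(\mathbb{L})$, $\Theta$ and $\theta(t_i\partial_{t_i})$ extend over $b$, compatibly with tensor products. The fiber at $b$ is the tangential stalk $\mathbb{L}_b\otimes C$. On it, $\Theta$ is the Sen operator of $G_k$, and $\theta(t_i\partial_{t_i})$ is a fixed nonzero multiple of the logarithm of the $i$-th generator of $I_b$.
\end{proposition}

The last assertion is the local description of the logarithmic functor in \cite{DLLZ}. In a toric chart, $\theta$ and $\Theta$ are the infinitesimal Galois actions on the decompletion of $\mathbb{L}\otimes\widehat{\cO}$, and decompletion commutes with restriction to boundary strata.

\subsection{Higgs structures}\label{higgs}
A \emph{level} is a finite quotient $Q$ of $\pi$. Let $Y\to S$ be the corresponding cover. Let $\cG$ be the completion of $\pi$ relative to $Q$, which is an extension of $Q$ by the Malcev completion of $\pi_1(Y)$ over $\QQ_p$. It has trivial center. Since surfaces are formal with Koszul cohomology, $\HH^*(\cG,U)=\HH^*(\pi,U)$ for every rational $\cG$-module $U$.

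A \emph{Higgs structure} over a field $\kappa\supseteq\QQ_p$ consists of:
\begin{itemize}
\item a cocharacter $\mu$ of $\Aut(\cG_\kappa)$, with weights $0,-1$ on $\HH_1(Y)$ and $-1$ on $\HH_2(Y)$;
\item a vector space $\fa$ of dimension $3g-3$, with a linear map $\theta$ to the weight $-1$ part of $\Lie\Out(\cG_\kappa)$ whose image is commutative.
\end{itemize}
We identify two structures if they are conjugate by an automorphism that is inner on $Q$.

Assume that $\varphi$ satisfies (c) for $P$, and put $K=C(B)$. Then $\varphi$ restricts to a homomorphism $G_K\to\ck_g$ with open image. Let $\nu_e$ be the logarithm of the Dehn twist about $c_e$, defined by means of a unipotent power.

\begin{lemma}\label{structure}
Every level carries a canonical Higgs structure over $\Kb$. These are compatible with passage to quotient levels, and $\sigma\in G_K$ transports the structure of $Q$ semilinearly to that of $\varphi(\sigma)Q$.

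There are an algebraically closed field $\kappa_0$ and an embedding $\Kb\subset\bigcup_n\kappa_0((t^{1/n}))$ such that, after $t$ is replaced by a root, each structure has a model over $\kappa_0[[t]]$ with constant $\mu$. On the special fiber the following hold.
\begin{enumerate}
\item $\theta$ identifies $\fa$ with the span of the $\nu_e$.
\item $\mu$ respects the decomposition into pants. That is, up to inner automorphisms it acts on the completed fundamental group of each piece, with weights $0,-1$ on $\HH_1$ of its covers and $-1$ on boundary curves, and it grades the Mayer--Vietoris sequence.
\end{enumerate}
\end{lemma}
\begin{proof}
We may shrink $B$, and enlarge $k$ to a finite extension of $\QQ_p$ over which $b$ and the boundary components are defined. Choose $3g-3$ boundary coordinates whose inertia generators span the same $\QQ_p$-space as the Dehn twists. Let $\fa$ be spanned by the corresponding vector fields $t_i\partial_{t_i}$.

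Let $\mathbf{O}\subset\Out(\cG)$ be the subgroup that is inner on $Q$. Pass to a generically finite cover of $B$ which, \'etale locally at $b$, extracts roots of the $t_i$. We can arrange that $\varphi$ takes values in $\mathbf{O}(\QQ_p)$, that $I_b$ acts unipotently, and that $\HH_1(Y,\QQ_p)$ is a local system. Then $\cH$ is a fiber functor on the representations of $\mathbf{O}$. Trivializing it over $\Kb$ places $\Theta$ and $\theta(\fa)$ in $\Lie\mathbf{O}$, uniquely up to conjugation. We define $\mu$ by the semisimple part of a lift of $\Theta$ to $\Lie\Aut(\cG)$; its weights are computed below. The compatibilities follow from functoriality.

Send the local coordinates at $b$ to $\lambda_it$, with the $\lambda_i$ algebraically independent over $C$. This gives the embedding of $\Kb$. The fiber functor extends over $\kappa_0[[t]]$, and its trivialization at $t=0$ lifts by smoothness. This gives (1).

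Compare the tangential section of $G_k$ at $b$ with a tangential section at the nodal curve of type $P$. Both act on an open subgroup of $\cT_P$ by the cyclotomic character. By Proposition \ref{known}(4), after enlarging $k$ they differ by elements of $\cT_P$. So the decomposition group at $b$ acts by automorphisms of the graph of groups, and on each vertex group it acts as on the fundamental group of $\PP^1-\{0,1,\infty\}$. The Sen operator lies in the Lie algebra of the Zariski closure of this action. This gives (2) and the weights at $b$, hence the weights everywhere. Finally, a cocharacter over $\kappa_0[[t]]$ is conjugate to its reduction.
\end{proof}

\subsection{One-forms}\label{forms}
Fix a Higgs structure over $\kappa$. Write $\cG=G\ltimes\cG_-$, where $G$ is the part fixed by $\mu$ and $\cG_-$ is the part of negative weight. Then $G^\circ$ is prounipotent and $G/G^\circ=Q$. Put
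$$W=\HH^1(\cG_-,\kappa)=\HH^1(\pi,\cO(G)).$$
This $G$-module has weight $1$, because $\Lie\cG$ is generated in weights $0$ and $-1$. For a $G$-module $V$ and a finite-dimensional $G$-module $U$, we write $V(U)=(V\otimes U)^G$. Recall that the tensor product of an injective module with any module is injective.

\begin{lemma}\label{duality}
\begin{enumerate}
\item $\HH^2(G,-)=0$. Hence $G^\circ$ is free, and quotients of injective modules are injective.
\item $\HH^1(\pi,U)=\HH^1(G,U)\oplus W(U)$ and $\HH^1(G,W)=\kappa$. The cup products $\langle\,,\rangle$ on $W(U)\times\HH^1(G,U^\vee)$ and on $U^G\times\HH^1(G,W\otimes U^\vee)$ are perfect.
\item $\Hom_G(V,W)=\HH^1(G,V)^\vee$ for every $V$. In particular it vanishes if $V$ is injective.
\item For $0\neq\alpha\in W^G$, the module $M=W/\kappa\alpha$ is injective, and $\dim M(U)=(2g-2)\dim U$.
\end{enumerate}
\end{lemma}
\begin{proof}
The group $\HH^2(\cG_-,\kappa)$ equals the coinvariants of $\cO(G)$. These vanish, since $\cO(G)$ has no coinvariants under any subgroup $\mathbb{G}_a$. So the Hochschild--Serre spectral sequence of $\cG_-\subset\cG$ has two rows, of weights $0$ and $1$, and it degenerates. As $\HH^2(\pi,U)$ has weight $1$, we get (1). Poincar\'e duality gives (2), and (3) follows by taking limits. By (2), the map $\alpha\colon\HH^1(G,U)\to\HH^1(G,W\otimes U)$ is dual to an injection. So $\HH^1(G,M\otimes U)=0$, and (4) follows from
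\begin{equation}\label{five}
0\to U^G\to W(U)\to M(U)\xrightarrow{\partial}\HH^1(G,U)\to\HH^1(G,W\otimes U)\to0
\end{equation}
and the Euler characteristic of $S$.
\end{proof}

Let $Q_1$ be a quotient of $Q$, with objects $G_1,W_1,M_1$, and let $N=\ker(G\to G_1)$. Applying (2) to $\cO(G_1)$ and comparing weights gives $\HH^1(N,\kappa)=0$ and $W^N=W_1$. Hence $M^N=M_1$. All the constructions below are compatible with these identifications.

For a subspace $\fb\subseteq\fa$, the map $\theta$ defines a graded extension $\mathcal{E}_\fb$ of $\fb$ by $\cG$, whose weight zero quotient is again $G$. Put $\Omega=\fb^\vee$ and $A=A_\fb=\HH^*(\mathcal{E}_\fb,\cO(G))$. This is a graded-commutative $G$-algebra. By weights, the spectral sequence of $\cG\subset\mathcal{E}_\fb$ gives exact sequences
\begin{equation}\label{algebra}
0\to\textstyle\bigwedge^n\Omega\to A^n\to\bigwedge^{n-1}\Omega\otimes W\to0.
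\end{equation}
We write $E=A^1$, and we denote the connecting map $W(U)\to\HH^1(G,U)\otimes\Omega$ by $\beta\mapsto(\xi\mapsto\xi\beta)$. Up to sign, this is the action of $\theta(\xi)$ on $\HH^1(\pi,U)$.

Let $\alpha\in W^G$ satisfy $\fa\alpha=\HH^1(G,\kappa)$, and take $\fb=\fa_\alpha:=\{\xi:\xi\alpha=0\}$. The preimage $E_0\subset E$ of $\kappa\alpha$ is a trivial $G$-module of dimension $2g-2$. The quotient
$$\overline{A}=A/{\textstyle\bigwedge}E_0={\textstyle\bigwedge}\Omega\otimes M$$
is a module over $\bigwedge E_0$. Choose a lift $\widetilde{\alpha}\in E_0$ of $\alpha$ and a basis $\omega_i$ of $\Omega$, and write $\widetilde{\alpha}u=\sum\omega_i\otimes D_iu$ for $u\in M$. The operators $D_i\in\End_G(M)$ commute, since $\widetilde{\alpha}^2=0$. For $\lambda\in E_0^\vee$, the operator $T(\lambda)=\lambda(\widetilde{\alpha})-\sum\lambda(\omega_i)D_i$ is independent of the choices. A joint eigenvalue of $T$ is a lift $a\in E_0$ of $\alpha$, and its eigenvectors are the $u$ with $au=0$.

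We call $\alpha$ \emph{good} if the joint eigenvalues on $M^G$ form a basis $(a_z)_{z\in Z}$ of $E_0$, after extending $\kappa$ if necessary. This condition is open and independent of the level. Let $T_z$ be the values of $T$ on the dual basis. Then $\sum T_z=1$ and $\sum a_zT_zu=0$. We call $\alpha$ \emph{split} if moreover the $T_z$ are orthogonal idempotents on all of $M$.

\subsection{Functions}\label{functions}
Let $\alpha$ be split, so that $M=\bigoplus M_z$ with $M_z=T_zM$. Let $\pr_z\colon W\to M_z$ be the projection, and let $W_z$ be its kernel. Let $F_z\subset W$ be the preimage of $M_z$, so that $W_z=\sum_{y\neq z}F_y$. Put $E_z=\{e\in E:a_ze=0\}$. Define $\xi_z\in\fa_\alpha$ by $(a_z-a_y)(\xi_z)=1$ for all $y\neq z$.

The following picture serves only as a guide. For an actual curve, $W$ consists of one-forms with coefficients in a $G$-torsor, and $Z$ is the set of zeros of $\alpha$. Dividing by $\alpha$ turns $F_z$ into the functions with a simple pole over $z$, and $\xi_z$ is the Schiffer variation at $z$.

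\begin{lemma}\label{product}
\begin{enumerate}
\item $E_z\to F_z$ is an isomorphism, and $E_zE_z=0$.
\item For $y\neq z$ there is a $G$-equivariant product $F_y\times F_z\to F_y+F_z$. It is commutative, has unit $\alpha$, and is associative on three distinct indices.
\item In $A_{\kappa\xi_z}$, where $A^2=W$, the $E_y$ with $y\neq z$ span an equivariant lift $\widetilde{W}_z$ of $W_z$. We have $A^1=E_z\oplus\widetilde{W}_z$ and $\widetilde{W}_z\widetilde{W}_z=0$, and $E_z\times E_y\to W$ is the product of (2).
\item If $\pr_z(W^G)\neq0$, then $\Hom_G(W_z,\kappa)=0$. So the equivariant lift in (3) is unique.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) We have $\overline{A}=\bigoplus_z\bigwedge(E_0/\kappa a_z)\otimes M_z$, so $E_z$ injects into $F_z$. If $e\in E$ lifts an element of $M_z$, then $a_ze$ lies in $\bigwedge^2E_0$ and is killed by $a_z$. So $a_ze\in a_zE_0$, which gives surjectivity. The product $E_z\otimes E_z\to A^2$ factors through the injective module $M_z\otimes M_z$. By \eqref{algebra}, $A^2$ is filtered by submodules of $W$. So the product vanishes by Lemma \ref{duality}(3).

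(2) Let $e\in E_y$ and $e'\in E_z$ lift $h$ and $h'$. Their product is killed by $a_y$ and $a_z$. The description of $\overline{A}$ then gives
$$ee'=a_ye_1'+e_1a_z\qquad(e_1\in E_y,\ e_1'\in E_z),$$
and $(e_1,e_1')$ is unique up to a multiple of $(a_y,-a_z)$. Define $hh'$ to be the image of $e_1+e_1'$ in $W$. For $e''\in E_w$ with $w\neq y,z$, applying this rule twice writes $ee'e''$ as $e_2a_za_w+a_ye_2'a_w+a_ya_ze_2''$. The image of $e_2+e_2'+e_2''$ in $W$ is $(hh')h''$, and it depends only on $ee'e''$. So the assertions follow from the same properties of $A$.

(3) On $\kappa\xi_z$, all the $a_y$ with $y\neq z$ become equal, and $a_z-a_y$ becomes the generator of $\Omega$. Substitute this in (1) and (2).

(4) The map $W^G\to M_z^G$ is surjective, so $\HH^1(G,W_z)=\kappa$. By Lemma \ref{duality}(3), every map $W_z\to W$ is a multiple of the inclusion. In particular, every map $W_z\to\kappa\alpha$ is zero.
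\end{proof}

For $h\in F_y$ with $y\neq z$, multiplication by $h$ followed by $\pr_z$ induces an operator $m_h$ on $M_z$. This extends linearly to $h\in W_z$. If $h\in F_y$, $h'\in F_w$ and $y,w,z$ are distinct, then
\begin{equation}\label{commute}
m_hm_{h'}=m_{hh'}=m_{h'}m_h.
\end{equation}

\begin{lemma}\label{trace}
There is a symmetric functional $\tau\colon(M\otimes M)^G\to\kappa$ with these properties.
\begin{enumerate}
\item It induces perfect pairings $M(U)\times M(U^\vee)\to\kappa$, and the $M_z$ are orthogonal.
\item $\tau(\pr_z\beta,\pr_z\beta')=\langle\beta,\xi_z\beta'\rangle$ for $\beta\in W(U)$ and $\beta'\in W(U^\vee)$.
\item The $m_h$ are self-adjoint: the maps $h\otimes u\otimes v\mapsto m_hu\otimes v$ and $h\otimes u\otimes v\mapsto u\otimes m_hv$ have the same composite with $\tau$ on $(F_y\otimes M_z\otimes M_z)^G$.
\end{enumerate}
\end{lemma}
\begin{proof}
The kernel of $W\otimes W\to M\otimes M$ is $\alpha\otimes W+W\otimes\alpha$. Map it to $W$ by sending $\alpha\otimes\beta$ and $\beta\otimes\alpha$ to $\beta$. Pushing out gives an extension of $M\otimes M$ by $W$. Let $\tau$ be its connecting map to $\HH^1(G,W)=\kappa$. Then $\tau$ is symmetric, and $\tau(\beta,v)=\langle\beta,\partial v\rangle$ for $\beta\in W(U)$. So $\tau$ maps \eqref{five} to the dual of the sequence for $U^\vee$, and it is perfect by the five lemma. The product of Lemma \ref{product} splits the extension over $M_y\otimes M_z$ for $y\neq z$. This proves (1). Lemma \ref{product}(3) gives $\xi_z\beta'=\partial\pr_z\beta'$, which proves (2).

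Divide the extension by the images of these splittings. The map $h\otimes f\otimes f'\mapsto hf\otimes f'-f\otimes hf'$ from $F_y\otimes F_z\otimes F_z$ to the quotient vanishes when one argument is $\alpha$. So it is an equivariant lift of the difference of the two maps in (3), and (3) follows.
\end{proof}

We extend $\tau$ to a perfect form on $M_z^{G^\circ}$ by averaging over $Q$. Suppose that $\cR\subset\End(M_z)$ is a commutative algebra generated by $G$-modules of operators that are self-adjoint in the sense of (3). Then (3) holds for words in the generators, by induction. It holds for $\cR$ too, since $(-\otimes M_z\otimes M_z)^G$ is exact. Therefore
\begin{equation}\label{adjoint}
\tau(ru,v)=\tau(u,rv)\qquad(r\in\cR^{G^\circ},\ u,v\in M_z^{G^\circ}).
\end{equation}

\subsection{The rigidity statement}
We return to the structures of Lemma \ref{structure}. When $\pr_z$ is nonzero on $W^G$, it defines a point $x_z$ of the projective space $\PP^{g-1}$ of functionals on $W^G$.

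\begin{proposition}\label{key}
\begin{enumerate}
\item Every good form is split at every level. For each $z$, the operators $m_h$ with $h\in W_z$ commute.
\item There is a pencil $\alpha=\alpha_0+s\alpha_1$ over $\Kb$ with good generic member and the following properties. For $z\in Z$, let $L_z$ be the field of definition of $a_z$ over $\Kb(s)$.
\begin{enumerate}
\item[(i)] The points $x_z$ are defined, distinct and nonconstant.
\item[(ii)] Every character of $\pi_1(\D)$ of $2$-power order is a product of characters $\chi$ of $2$-power order for which $m_h$ is invertible at all levels, for some $h\in W_z(\chi)$.
\item[(iii)] There are a quadratic character $\epsilon$ of $\pi$ and elements $u\in M_z(\epsilon)$, $u_0\in M_z^G$ such that $\tau(u,u)/\tau(u_0,u_0)$ is not a square in $L_z$.
\end{enumerate}
\end{enumerate}
\end{proposition}
The proof is given in Section \ref{finish}.

\section{Proof of Theorem \ref{main}}
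\subsection{Reduction to the generic point}
Suppose that $f$ is dominant. Then $f_*$ is open. Given a pants decomposition, take a monomial valuation of rank $3g-3$ centered at the corresponding point of $\overline{\mathcal{M}}_g$. Extend it to $\kb(B)$ by a Gauss extension followed by a finite one. Its inertia group maps onto an open subgroup of the local fundamental group at that point. Choose a compactification that maps to the coarse space $\overline{M}_g$, and let $b$ be a general point of the center of the valuation. This proves (a)$\Rightarrow$(b), and (b)$\Rightarrow$(c) is clear. Uniqueness follows from Proposition \ref{known}(1)--(3). The remaining implication reduces to the following statement.

\begin{proposition}\label{generic}
Assume (c). There are a smooth projective curve $X$ of genus $g$ over $K$ and an isomorphism $\iota\colon\pi_1(X_{\Kb})\to\Pi$ that carries the outer action of $G_K$ to $\varphi$.
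\end{proposition}

Indeed, $X$ extends over $B_C$ by Proposition \ref{known}(2). Spreading out and specializing gives a family with the same geometric monodromy over $B_{k'}$, for some finite Galois extension $k'/k$. By Proposition \ref{known}(3), its arithmetic monodromy is also $\varphi$. By Proposition \ref{known}(1)--(3), it is uniquely isomorphic to each of its Galois conjugates. So it descends to a morphism $f\colon B\to\mathcal{M}_{g,k}$, and $\iota f_*\iota^{-1}=\varphi$ for some $\iota\in\Out(\Pi)$. The group $f_*(I_b)$ has rank $3g-3$. Inertia groups of a function field have rank at most its transcendence degree, so $f$ is dominant.

It remains to see that $\iota\in\ck_g$. By stable reduction, $f_*(I_b)$ is commensurable with a conjugate of some $\cT_{P'}$. So we may assume that $\iota$ conjugates an open subgroup of $\cT_{P'}$ to one of $\cT_P$. In the homology of a finite cover, the pants generate the invariants of any sufficiently small open group of twists, and the curves generate the orthogonal complement of these invariants. Hence Proposition \ref{known}(5) applies. After composing with a mapping class, $P'=P$ and $\iota$ is trivial on the graph. Now apply the last paragraph of the proof of Lemma \ref{structure} to both $f_*$ and $\varphi$. It shows that on each vertex group, $\iota$ commutes with the outer Galois action of a $p$-adic field on the fundamental group of $\PP^1-\{0,1,\infty\}$. Since $\iota$ fixes the cusps, it is inner there by Proposition \ref{known}(1). Thus $\iota\in\cT_P$.

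The rest of this section proves Proposition \ref{generic}.

\subsection{The spectral curve}
Let $X\to\PP^1$ be the cover of degree $2g-2$ whose generic fiber is the set $Z$ of Proposition \ref{key}(2). Here $X$ is smooth and projective over $\Kb$, and possibly disconnected.

\begin{lemma}\label{genus}
The curve $X$ is connected of genus $g$.
\end{lemma}
\begin{proof}
We first show that $h^1(X,\cO_X)\leq g$. On the pencil, let $\mathcal{K}$ be the kernel of the map $\fa\otimes\cO\to\HH^1(G,\Kb)\otimes\cO(1)$ given by $\xi\mapsto\xi\alpha$. It is a subbundle of a trivial bundle, and $\deg\mathcal{K}\geq-g$. So $h^1(\mathcal{K}(-1))=-\deg\mathcal{K}\leq g$. Taking the fibers of $\mathcal{K}$ for $\fb$ makes $E_0$ a vector bundle, with
$$0\to\cO\to E_0^\vee(-1)\to\mathcal{K}(-1)\to0.$$
The map $T$ sends $E_0^\vee(-1)$ to regular endomorphisms of the bundle with fibers $M^G$. Their eigenvalues are integral over $\cO$. So $E_0^\vee(-1)$ is a subsheaf of full rank in the direct image of $\cO_X$, and the bound follows.

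It now suffices to show that each component has genus at least $g$. Let $L_z$ be its function field, and let $\mathfrak{X}$ be the group of characters of $\pi$ of $2$-power order. The characters $\chi$ that have the property in Proposition \ref{key}(2)(ii) generate a subgroup of $\mathfrak{X}$. This subgroup is stable under an open subgroup of $G_K$, and it contains a nonzero divisible group. Every open subgroup of $\ck_g$ acts irreducibly on $\HH^1(\pi,\QQ_2)$, so the subgroup is all of $\mathfrak{X}$.

Hence each $M_z(\chi)$ is a line. The sum $\bigoplus_{\chi\in\mathfrak{X}}M_z(\chi)$ is generated by $u_0$ under the commuting operators $m_h$ with $h\in W_z(\chi)$, $\chi\in\mathfrak{X}$. It is thus a graded algebra with unit $u_0$, in which every nonzero homogeneous element is invertible. This is an $\HH_1(\pi,\ZZ_2)$-torsor over $L_z$. By \eqref{adjoint},
\begin{equation}\label{square}
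u^2=\frac{\tau(u,u)}{\tau(u_0,u_0)}\,u_0\qquad(u\in M_z(\epsilon)),
\end{equation}
so the torsor is nontrivial by (iii). We obtain a nonzero map $\HH^1(\pi,\QQ_2)\to\HH^1(L_z,\QQ_2)$ that is equivariant for an open subgroup of $G_K$. By irreducibility it is injective. Its residue at a closed point is a functional fixed by an open subgroup, hence is zero. So the component has first Betti number at least $2g$.
\end{proof}

\subsection{Independence of the one-form}\label{independence}
Let $\cZ$ be the variety of pairs $(\alpha,z)$, with $\alpha$ good and taken up to scalars, and with $\pr_z(W^G)\neq0$. By Lemma \ref{genus} it is irreducible. In particular all the $M_z(U)$ have the same dimension, which is $\dim U$.

Fix $(\alpha,z)\in\cZ$, and let $\alpha'\in W_z^G$. The lift of $\alpha'$ to $\widetilde{W}_z$ is invariant, so $\xi_z\alpha'=0$. Multiplication by this lift in $A_{\Kb\xi_z}$ induces one of the operators $T(\lambda)$ attached to $\alpha'$, with $\lambda|_\Omega=-\xi_z$. This operator kills $W_z$. On $M_z^G$ it is a scalar that depends linearly on $\alpha'$ and is nonzero for $\alpha'=\alpha$.

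So for $\alpha'$ in a Zariski neighborhood of $\alpha$ in $W_z^G$, the operator has rank one on $(W/\Kb\alpha')^G$. It is then a multiple of one of the idempotents $T_{z'}$ of $\alpha'$. Hence $\xi_{z'}$ is proportional to $\xi_z$, and $W_z\subseteq W_{z'}$. By Lemma \ref{product}(4), $\widetilde{W}_z\subseteq\widetilde{W}_{z'}$. So the lift of $\alpha$ kills $\widetilde{W}_{z'}$, which means that $T_z$ kills $W_{z'}$. Therefore $W_{z'}=W_z$ and $x_{z'}=x_z$.

It follows that $(\alpha,z)\mapsto x_z$ has fibers of codimension one, so the closure of its image is an irreducible curve $X'\subset\PP^{g-1}$. By Proposition \ref{key}(2)(i), $\cZ$ maps birationally to $\{(\alpha,x):x\in X',\ \alpha(x)=0\}$. So for general $\alpha$, the set $Z$ is the hyperplane section of $X'$, and $X$ is the normalization of $X'$. The curve $X'$ is canonical, so it descends to $K$, and so does $X$. It spans $\PP^{g-1}$, since $\bigcap_zW_z=\Kb\alpha$. Hence any three general points of $X'$ lie on a general hyperplane.

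For general $x\in X$, the objects $W_x$, $M_x$ and the line spanned by $\xi_x$ depend only on $x$. Up to a scalar, so does the restriction of $\tau$ to $M_x$. This follows from Lemma \ref{trace}(2), because $(W\otimes W)^G\to(M_x\otimes M_x)^G$ is surjective. Indeed, $W_x\otimes M_x$ is injective, and $\HH^1(G,W\otimes W_x)$ has dual $\Hom_G(W_x,\Kb)=0$.

\subsection{Constructing the covers}
Let $L=\Kb(X)$, and let $x$ be the generic point of $X$. Take a general closed point $y$ and an element $e\in A^1_{L\xi_y}$ whose image lies in $W_x$. Choose a good form that vanishes at $x$ and $y$. By Lemma \ref{product}(3), multiplication by $e$ induces an operator on $M_x$, and these operators are exactly the $m_h$ with $h\in F_y$. Their definition does not involve the good form. Let $\cR\subset\End(M_x)$ be the $L$-algebra they generate as $y$ varies.

\begin{lemma}\label{cyclic}
The algebra $\cR$ is commutative, and $M_x=\cR u_0$ for a generator $u_0$ of $M_x^G$.
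\end{lemma}
\begin{proof}
For general $(y,y')$, the points $x,y,y'$ are zeros of one good form, so the corresponding operators commute by \eqref{commute}. For fixed elements of $A^1_\fa$, the commutator is bilinear in $(\xi_y,\xi_{y'})$. So it vanishes for all pairs.

Let $(\alpha,y)\in\cZ$ be general, and let $a\in\widetilde{W}_y$ lift $\alpha$. By Lemma \ref{product}(3), every element of the space $F_y$ attached to $\alpha$ has the form $ea$. Since $W=W_x+W_y$ and $\widetilde{W}_ya=0$, we may assume that $e$ lies over $W_x$. As $\pr_x\alpha\in Lu_0$, we get $\pr_x(F_y)\subseteq\cR u_0$.

Let $\lambda$ be an $L$-linear functional on $M_x/\cR u_0$, regarded as a functional on $W\otimes L$. Let $\beta\in W$, and let $\beta_{\alpha,y}\in F_y$ lift $\pr_y\beta$. Locally on $\cZ$, these lifts vary algebraically in a fixed finite-dimensional subspace of $W$. On this subspace, $\lambda$ specializes to a functional $\lambda_{x'}$ at every general $x'\in X$. We have shown that $\lambda_{x'}(\beta_{\alpha,y})$ vanishes identically in $x'$ and $(\alpha,y)$. Put $x'=y$. Since $\beta-\beta_{\alpha,y}\in W_y$, we get $\lambda_y(\beta)=0$ for general $y$. So $\lambda=0$.
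\end{proof}

Thus $M_x\cong\cR$ is a $G$-algebra. Its subalgebra $M_x^{G^\circ}$ has dimension $|Q|$, and its $Q$-invariants are $L$. By \eqref{adjoint}, the perfect form $\tau$ on it satisfies $\tau(u,v)=\tau(uv,1)$. The nilradical has no $Q$-invariants, so the invariant functional $\tau(-,1)$ vanishes on it. Being an ideal, it is therefore zero. Hence $\operatorname{Spec}M_x^{G^\circ}$ is a $Q$-torsor over $L$.

These torsors are canonical and compatible with quotient levels. They define a homomorphism
$$\iota\colon G_L\to\Pi$$
up to conjugation. By Lemma \ref{structure}, it carries the outer action of $G_K$ to $\varphi$. By \eqref{square} and Proposition \ref{key}(2)(iii), it is nonzero on $\HH^1(\Pi,\ZZ/2\ZZ)$.

\subsection{Applying the monodromy}
We first show that $\iota$ is unramified. Let $c$ be a pro-$\ell$ element in the image of the inertia group of a closed point of $X$. Its conjugacy class is fixed by an open subgroup of $\ck_g$. Let $Y'$ be any finite cover of $S$ whose fundamental group contains $c$. A power of the product of the twists of $P$ lifts to a positive multitwist on $Y'$ that fixes the class of $c$ in $\HH_1(Y',\ZZ_\ell)$. By the Picard--Lefschetz formula, $c$ maps to zero in the homology of the dual graph of $Y'$.

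It follows that $c$ fixes a vertex of the dual graph of every Galois cover $Y$. Otherwise all stabilizers in the cyclic $\ell$-group generated by $c$ would lie in its subgroup of index $\ell$. The graph of $Y/\langle c\rangle$ would then have a $\ZZ/\ell\ZZ$-cover that detects $c$. By compactness, $c$ is conjugate into some $\widehat{\pi}_1(S_z)$. The same argument applies to $\gamma P$, so $c$ dies in the fundamental group of the graph of $\gamma P$. Lemma \ref{translate} gives $c=1$.

So $\iota$ factors through $\pi_1(X_{\Kb})$. By irreducibility and Lemma \ref{genus}, it is an isomorphism on $\HH^1(-,\QQ_2)$, and hence on $\HH^2(-,\QQ_2)$. Suppose that its image lies in an open subgroup $\Pi'$. By Poincar\'e duality, $\HH^1(\Pi',\QQ_2)$ injects into $\HH^1(X_{\Kb},\QQ_2)$, which forces $\Pi'=\Pi$. Thus $\iota$ is a surjection between isomorphic finitely generated profinite groups, and so it is an isomorphism. This proves Proposition \ref{generic}.

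\section{Finishing the proof of Proposition \ref{key}}\label{finish}
\subsection{The special fiber}
We work on the special fiber of Lemma \ref{structure}, over a field $\kappa\supseteq\kappa_0$. The curves $c_e$ have weight $-1$, so they have finite order in $G$. We have $\HH^1(G,\kappa)=\HH^1(\D,\kappa)$, and the numbers $\alpha_e=\alpha(c_e)$ identify $W^G$ with the space of flows on $\D$. Assume that all $\alpha_e$ are nonzero. For a piece $\Sigma$, put $O_\Sigma=\HH^0(\Sigma,\cO(G))$, and write $O_z$ when $\Sigma=S_z$.

\begin{lemma}\label{cusp}
The form $\alpha$ is good and split, and $Z$ is the set of vertices of $\D$. Orienting the edges at $z$ outwards, we have
$$M_z=\HH^1(S_z,\cO(G))/O_z\alpha,\qquad\xi_z=\pm\sum_{e\ni z}\nu_e/\alpha_e.$$
If $\beta\in W_z$ restricts to $h\alpha$ on $S_z$, with $h\in O_z$, then $m_\beta$ is multiplication by $h$.
\end{lemma}
\begin{proof}
By weights, the Mayer--Vietoris sequence with coefficients in $\cO(G)$ breaks into
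$$0\to\kappa\to\bigoplus_zO_z\to\bigoplus_e\HH^0(c_e)\to0,\qquad0\to W\to\bigoplus_z\HH^1(S_z)\to\bigoplus_e\HH^1(c_e)\to0.$$
Multiplication by $\alpha$ maps the first sequence to the second. It is bijective on the last terms, because $c_e$ acts with finite order and $\alpha_e\neq0$. In particular it is injective on each $O_z$. Hence $M=\bigoplus M_z'$, where $M_z'=\HH^1(S_z)/O_z\alpha$.

By the Picard--Lefschetz formula, $\fa\alpha=\HH^1(\D,\kappa)$, and $\sum n_e\nu_e$ lies in $\fa_\alpha$ exactly when $(n_e\alpha_e)$ is a coboundary. Lift the twists to automorphisms that fix $\pi_1(S_z)$. These lifts have weight $-1$, so restriction gives a ring homomorphism
$$r_z\colon A\to\HH^*(S_z,\cO(G))\otimes{\textstyle\bigwedge}\Omega.$$
Let $a_z\in E_0$ be the lift of $\alpha$ with $r_z(a_z)=\alpha$. If $e$ joins $y$ and $z$, the two lifts of the twist about $c_e$ differ by conjugation by $c_e$. So $(a_z-a_y)(\sum n_{e'}\nu_{e'})=\pm n_e\alpha_e$. Thus the $a_z$ form a basis, and $\xi_z$ is as stated. The $r_z$ identify $\overline{A}$ with $\bigoplus\bigwedge\Omega\otimes M_z'$, and $a_z$ kills the summand of index $z$. So $\alpha$ is split and $M_z=M_z'$.

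Finally, let $\widetilde{\beta}\in E_y$ with $y\neq z$. Write $r_z(\widetilde{\beta})=h\alpha+\omega$ with $\omega\in O_z\otimes\Omega$. The equation $a_y\widetilde{\beta}=0$ forces $r_z(\widetilde{\beta})=h\,r_z(a_y)$. This gives the last assertion.
\end{proof}

We will use a normal subgroup $N\subseteq G$ in one of two situations.
\begin{itemize}
\item[(I)] $Q$ is a quotient of $\pi_1(\D)$, and $N=G$.
\item[(II)] $N=\ker(G\to G_1)$ for a quotient level $Q_1$, and for every piece $\Sigma$ the image of $\pi_1(\Sigma)$ in $Q$ injects into $Q_1$.
\end{itemize}

\begin{lemma}\label{generate}
In both situations, and for any $w\neq z$, the space $M_z$ is generated by $M_z^N$ under the operators $m_h$ with $h\in F_y$ and $y\neq z,w$.
\end{lemma}
\begin{proof}
Let $\Sigma$ be the component of $S_z\cup S_w$ that contains $S_z$, and let $H$ be the Zariski closure of $\pi_1(\Sigma)$ in $G$. We claim that $H\cap N=1$. In (I), all the $c_e$ die in $G$, and they normally generate $\pi_1(\Sigma)$. So $H=1$.

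In (II), $H/H^\circ$ injects into $Q_1$. A component $\Sigma'$ of the preimage of $\Sigma$ in $Y$ maps homeomorphically to a subsurface of $Y_1$. The group $H^\circ$ is generated by lifts of a basis of the weight zero part of $\HH_1(\Sigma')$. The kernel of $\HH_1(\Sigma')\to\HH_1(Y_1)$ is spanned by combinations of boundary curves, so it has weight $-1$. The generators are therefore independent in the abelianization of the free group $G_1^\circ$. So they generate their image freely, and $H^\circ$ injects. This proves the claim.

Consequently $\cO(G)^N\to\cO(H)$ is surjective. Since $H^\circ$ is prounipotent inside the prounipotent group $G^\circ$, the quotient $G/H$ is affine, with ring $O_\Sigma$. The multiplication map $O_\Sigma\otimes\cO(G)^N\to\cO(G)$ is a map of equivariant sheaves on $G/H$ that is surjective on the fiber at the origin. So it is surjective. The functor $\HH^1(S_z,-)$ is right exact, and hence $M_z=O_\Sigma\cdot M_z^N$.

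It remains to realize each $h\in O_\Sigma$ by an allowed operator. Consider the class on $S_z\cup S_w$ that equals $h\alpha$ on $\Sigma$ and is zero on the other component, if there is one. The obstruction to extending it to $S$ lies in $\HH^2(S,S_z\cup S_w;\cO(G))$. This is the space of coinvariants of $\cO(G)$ under the fundamental group of the complement. The graph $\D-\{z,w\}$ is connected, with first Betti number at least $g-4\geq1$. So the closure of this group in $G$ contains $\mathbb{G}_a$, and the coinvariants vanish. An extension $\beta$ lies in $W_z\cap W_w=\sum_{y\neq z,w}F_y$, and $m_\beta=h$ by Lemma \ref{cusp}.
\end{proof}

\subsection{The key statement}
Now work over $R=\kappa[[t]]$, with a form $\alpha$ whose reduction is as above. Since $\mu$ is constant, so are $G$ and $W$, and only the product of $A$ varies. By Hensel's lemma, the eigenvalues $a_z$ on $M^G$ lift to $R$. The decomposition of each $M(U)$ also lifts, functorially in $U$. We obtain $M=\bigoplus M_z$, with $T_w\equiv0\pmod t$ on $M_z$ for $w\neq z$.

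\begin{proposition}\label{deform}
Assume (I), or assume (II) together with Proposition \ref{key}(1) at level $Q_1$. Then $\alpha$ is split over $R$, and the operators $m_h$ commute on each $M_z$.
\end{proposition}
\begin{proof}
Fix $z$, and suppose that for some $n\geq1$ the restriction $T_w|_{M_z}$ is divisible by $t^n$ for all $w\neq z$. Let $\Delta_w$ be the reduction of $t^{-n}T_w|_{M_z}$. The relation $\sum a_wT_wu=0$ gives
$$a_zu\equiv-t^n\sum_{w\neq z}a_w\Delta_wu\pmod{t^{n+1}}\qquad(u\in M_z).$$
As in Lemma \ref{product}(1), we can lift $u$ to $e'\in E$ so that
$$a_ze'\equiv-t^n\Big(\sum_{w\neq z}a_we_w'+\eta\Big)\pmod{t^{n+1}}.$$
Here $\eta\in\bigwedge^2E_0$, and $e_w'\in E_z$ lifts $\Delta_wu$ on the special fiber. Let $y\neq z$, and let $e\in E$ reduce to the element of $E_y$ over some $h\in F_y$.

Modulo $t$, the component of $ee'$ in $\Omega\otimes M_z$ is $a_ym_hu$, and $e\eta$ has no component at $z$. Now compare the components at $z$ of the two sides of $a_z(ee')=-e(a_ze')$, modulo $t^{n+1}$. We get
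$$\sum_{w\neq z}a_ya_w\,\Delta_wm_hu=\sum_{w\neq z}a_ya_w\,m_h\Delta_wu\quad\text{in }\textstyle\bigwedge^2(E_0/\kappa a_z)\otimes M_z.$$
So $\Delta_w$ commutes with $m_h$ for $h\in F_y$ and $y\neq z,w$. Moreover $\Delta_w$ kills $M_z^N$. This holds by the choice of the $a_z$ in (I), and by hypothesis in (II). By Lemma \ref{generate}, $\Delta_w=0$. Induction on $n$ shows that $\alpha$ is split.

By \eqref{commute}, it remains to treat $h,h'\in F_w$ with the same index $w$. Their commutator defines a map
$$\Phi\colon M_w\otimes M_w\otimes M_z\to M_z,\qquad\Phi(h,h',u)=[m_h,m_{h'}]u.$$
Let $f\in F_y$ with $y\neq z,w$. We have $m_fm_h=m_{fh}$, and the part of $fh$ in $F_y$ gives an operator that commutes with $m_{h'}$. So $\Phi$ commutes with $m_f$ in each of its three arguments. Also $\Phi$ vanishes on $N$-invariant arguments. In (I) this is because $M_w^G$ has rank one, and in (II) it is the hypothesis. If $\Phi$ is divisible by $t^n$, then Lemma \ref{generate} for $(z,w)$ and $(w,z)$ shows that $t^{-n}\Phi$ vanishes modulo $t$. Hence $\Phi=0$.
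\end{proof}

\begin{proof}[Proof of Proposition \ref{key}]
(1) Both assertions are closed conditions on the good form. So it suffices to treat a generic one, which we get by adjoining its coordinates to $\kappa_0$. By case (I) of Proposition \ref{deform}, they hold at every level that factors through the graph of $P$. Choose $\gamma\in\Gamma_g\cap\varphi(G_K)$ as in Lemma \ref{translate}. By Lemma \ref{structure}, they also hold at every level $Q_1$ that factors through the graph of $\gamma P$.

Let $Q$ be any level. By Lemma \ref{translate}, we can choose such a $Q_1$ so that $\pi_1(\Sigma)\to Q$ factors through the image in $Q_1$, for every piece $\Sigma$. The image of $\pi$ in $Q\times Q_1$ then satisfies (II). So the assertions hold at this level, and hence at its quotient $Q$.

(2) Choose $\alpha_0,\alpha_1$ over $\Kb$ that are regular at $t=0$ and have general reductions. Take $\kappa=\kappa_0(s)$. Then $L_z$ embeds in $\bigcup_n\kappa((t^{1/n}))$. The assertions are unchanged if we enlarge the uncountable algebraically closed field $\Kb$, so we may check them on the model over $R$.

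(i) The three functionals $\alpha'\mapsto\alpha'_e$ with $e\ni z$ span a line in $\PP^{g-1}$. These lines are distinct. By Lemma \ref{cusp}, $x_z$ reduces to the point of this line where $\alpha$ vanishes, and that point moves with $s$.

(ii) Let $\chi$ be a character of $\pi_1(\D)$ that is nontrivial on $\pi_1(\D-\{z\})$. On the special fiber, $W(\chi)\to\HH^1(S_z,\chi)$ is surjective, because $\chi$ has no coinvariants on the complement of $S_z$. So $W(\chi)\to M_z(\chi)$ is surjective, and its kernel contains a class that restricts to $\alpha$ on $S_z$. By Lemma \ref{cusp}, this class acts as multiplication by an invertible function on $G$. It lifts to an element $h\in W_z(\chi)$ over $R$, and $m_h$ is invertible on each $M_z(U)$ by Nakayama's lemma. Every character of $\pi_1(\D)$ of $2$-power order is a product of two such characters of $2$-power order.

(iii) Let $e_1,e_2,e_3$ be the edges at $z$, and write $q_i=\alpha_{e_i}$ on the special fiber. Let $\epsilon$ be the quadratic character dual to a cycle of $\D$ through $e_1$ and $e_2$. It is nontrivial on $c_{e_1}$ and $c_{e_2}$, and trivial on $c_{e_3}$. Since $\epsilon$ is nontrivial on the connected complement of $c_{e_3}$, this curve is nonzero in $\HH_1(S,\epsilon)$. So some $\beta\in W(\epsilon)$ has $\beta(c_{e_3})\neq0$. Let $\alpha'\in W^G$ be general, with values $q_i'$. Put $u=\pr_z\beta$ and $u_0=\pr_z\alpha'$. By Lemma \ref{trace}(2), Lemma \ref{cusp} and the Picard--Lefschetz formula, modulo $t$ and up to nonzero constants we have
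$$\tau(u,u)=\frac{\beta(c_{e_3})^2}{q_3},\qquad\tau(u_0,u_0)=\sum_{i=1}^3\frac{(q_i')^2}{q_i}=-\frac{(q_1q_2'-q_2q_1')^2}{q_1q_2q_3}.$$
The ratio has the square class of $q_1q_2$ in $\kappa_0(s)$. This is nontrivial, since $q_1$ and $q_2$ are nonproportional linear functions of $s$.
\end{proof}

\subsection{Relation with \cite[Theorem B]{BF}}\label{relation}
The closest earlier result is due to Boggi and Funar. They show that isomorphisms between congruence covers of moduli stacks of curves correspond to Galois-equivariant isomorphisms of their procongruence groups that preserve the stabilizers of multicurves. Their theorem covers low genus, marked points and all sub-$p$-adic fields, but its source is already a moduli space. In Theorem \ref{main} the source is an arbitrary variety, the homomorphism need not be injective, and the family of curves has to be constructed.

The Hom-form of the anabelian conjecture for hyperbolic curves is due to Mochizuki \cite{Mo1}, who introduced Hodge--Tate theory to the subject. Carlson \cite{Car} treats dominant maps to proper hyperbolic polycurves. Luo and Watanabe \cite{LW} classify the sections of the fundamental group extension of the generic pointed curve.

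The construction of $X$ is modelled on three classical ideas. These are the rank one property of Schiffer variations \cite{Gri}, the use of critical values of an abelian integral as canonical coordinates \cite{Dub}, and the degeneration of canonical curves to graph curves \cite{BE}.

\end{document}
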